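\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\NN}{\mathcal N}
\newcommand{\1}{\mathbf 1}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[A conformally invariant scaling limit]{Vertex-Reinforced Jump Process and a conformally invariant multifractal limit of the supersymmetric hyperbolic sigma model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The mixing field of the Vertex-Reinforced Jump Process (VRJP) is the supersymmetric hyperbolic sigma model, a model for the Anderson transition. We study it on $\Z^d$ for a class of weights asymptotic to $g|x-y|^{-2d}$, the decay at which Anderson models are predicted to be critical. For every $d\ge1$ and $g>0$, we show that the field converges, as the mesh tends to zero, to a random measure which depends only on $g$ and on the domain, and which is covariant under M\"obius transformations. If $d=1$, or if $g$ is small, this measure is singular and has no atoms. We compute the limit of its multifractal spectrum as $g\to0$, which is not a parabola. When $d=1$ or $g$ is small we also show that the VRJP, stopped at an exponential time of mean $t$, has a nondegenerate limit on the scale $t^{1/d}$.
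\end{abstract}

\maketitle

\section{Introduction}

Fix $d\ge1$ and $g>0$, and denote the Euclidean norm by $|\cdot|$. Let $W:\Z^d\setminus\{0\}\to[0,\infty)$ be an even function such that
\begin{equation}\label{weights}
\lim_{|z|\to\infty}|z|^{2d}\,W(z)=g,\qquad W(z)\le g\,(|z|+\sqrt d)^{-2d}\quad\text{for all }z.
\end{equation}
An example is $W(z)=g(b+|z|)^{-2d}$ with $b\ge\sqrt d$. Give the edge $\{x,y\}$ the weight $W_{xy}=W(x-y)$. The Vertex-Reinforced Jump Process (VRJP) with these weights is the process $(Y_t)_{t\ge0}$ which, given its past, jumps from $x$ to $y$ at rate
\[
W_{xy}\Big(1+\int_0^t\1_{\{Y_s=y\}}\,ds\Big).
\]

Sabot and Tarr\`es \cite{st} proved that on a finite graph the VRJP is a time-changed mixture of Markov jump processes. They identified the mixing field with the supersymmetric hyperbolic sigma model $\mathbb H^{2|2}$, which Zirnbauer \cite{zirnbauer} had introduced to study the Anderson transition. For nearest-neighbour weights in dimension $d\ge3$, this model has a localized phase \cite{ds} and a delocalized phase \cite{dsz}, and Poudevigne \cite{poudevigne} showed that the VRJP passes from recurrence to transience at a single point.

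The main interest of such a model lies in its critical behaviour. Critical states of Anderson models are expected to be multifractal, and to spread over a distance $t^{1/d}$ in time $t$; see \cite{em}. Whether they are conformally invariant is a debated question. Padayasi and Gruzberg \cite{pg} argue that conformal invariance, together with assumptions on operator products, would force the multifractal spectrum to be a parabola.

The best understood critical systems in the physics literature are those with hopping amplitudes of order $|x-y|^{-d}$. This is the borderline decay in Anderson's paper \cite{anderson}. Levitov \cite{levitov} predicted that it produces a line of critical points, and for $d=1$ this line is the critical power-law band matrix ensemble of \cite{mfdqs}. The weights of a sigma model correspond to squared amplitudes, which leads to \eqref{weights}.

Rigorous work on long-range $\mathbb H^{2|2}$ models has concentrated on two settings. On $\Z^d$, Disertori, Merkl and Rolles \cite{dmr2} proved transience of the VRJP for large, slowly decaying weights. On hierarchical lattices they found an exact coarse-graining \cite{dmr1}. Wang and Zeng \cite{wz} proved recurrence and decay of fractional moments there, and Huang, Wang and Zeng \cite{hwz} reversed the coarse-graining to construct a limiting random measure. This last work is the closest to ours. Its construction relies on the tree structure of the lattice, and the limit has no Euclidean symmetry. A different kind of limit, for nearest-neighbour weights on the line, was obtained in \cite{lst}. To our knowledge, no critical scaling limit of the model on $\Z^d$ was known.

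We obtain such a limit in every dimension. In Section 2, Theorem \ref{continuum}, we construct the model on open subsets of $\R^d$ and show that it is the limit of a large class of discretizations. Section 3 contains our two main statements. Theorem \ref{lattice} says that the mixing field of the VRJP with weights \eqref{weights} converges to a M\"obius covariant random measure. Theorem \ref{multifractal} says that this measure is singular and has no atoms if $d=1$ or $g$ is small, and gives its multifractal spectrum in the limit $g\to0$. In particular we get a non-Gaussian, conformally covariant scaling limit of a spin model on $\Z^3$. The proofs are in Section 4. In Section 5, Theorem \ref{walk}, we return to the VRJP and show that it moves on the scale $t^{1/d}$.

The convergence comes from combining the coarse-graining identity of \cite{dmr1} with the monotonicity theorem of \cite{poudevigne}. Viewing the lattice model inside a self-similar continuum model is an idea borrowed from critical long-range percolation \cite{baumler,dfh}. The harder point is that the limit is not trivial when $d\ge2$, since the classical conductance of an annulus then diverges with its size. We prove this by a multiscale argument in which the long edges are replaced by one auxiliary vertex.

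The results have three limitations. They do not cover the critical point of the nearest-neighbour model. We do not know how to remove the upper bound in \eqref{weights} from the proof of convergence. Finally, at fixed $g$ we bound the upper and lower multifractal exponents, but do not prove that they coincide.

\section{From finite networks to random measures}

A \emph{network} is a finite set $V$ with weights $W_{ij}=W_{ji}\ge0$, $i\ne j$, and pinnings $\eta_i\ge0$. We regard $\eta_i$ as the weight $W_{i\delta}$ of an edge to a root $\delta$, and assume that the edges of positive weight connect $V\cup\{\delta\}$. We write $W(A,B)=\sum_{i\in A,j\in B}W_{ij}$. To \emph{wire} a set of vertices is to replace it by a single vertex and add up the weights. The set may contain the root.

By \cite[Theorem 2]{st}, the VRJP started at $\delta$ is a time change of a mixture of Markov jump processes with rates $\frac12W_{ij}\psi_j/\psi_i$, where $\psi_\delta=1$. We call $\psi$ the \emph{field} of the network. Its logarithm is the horospherical coordinate of the $\mathbb H^{2|2}$ model. We use four known facts. The first three are in \cite{stz,sz}, where our $\beta$ is denoted by $2\beta$. The fourth is the monotonicity theorem of \cite{poudevigne}.

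\smallskip
\noindent(N1) For $\beta\in\R^V$ let $H=\operatorname{diag}(\beta)-(W_{ij})_{i,j\in V}$ and $G=H^{-1}$. Then
\begin{equation}\label{density}
\frac{\1_{\{H>0\}}}{\sqrt{(2\pi)^{\#V}\det H}}\exp\Big(-\tfrac12\langle1,H1\rangle-\tfrac12\langle\eta,G\eta\rangle+\langle\eta,1\rangle\Big)
\end{equation}
is a probability density, and under it we can take $\psi=G\eta$. We have $\E\psi_i=1$ and $\Cov(\psi_i,\psi_j)=\E G(i,j)$. The entry $G(i,j)$ is the sum, over paths from $i$ to $j$, of the product of the edge weights divided by the product of the $\beta$'s along the path. It is therefore nonnegative and nonincreasing in $\beta$.

\smallskip
\noindent(N2) For $U\subset V$, the law of $\beta_U$ is that of the network in which $V\setminus U$ is wired to the root. Let $G_U$ be the inverse of the restriction of $H$ to $U$. Given $\beta_U$, the restriction of $(\psi,G)$ to $V\setminus U$ is distributed as in the network on $V\setminus U$ with weights
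\[
W_{ij}+\sum_{k,l\in U}W_{ik}G_U(k,l)W_{lj},\qquad i,j\in(V\setminus U)\cup\{\delta\}.
\]
In particular $\E[\psi_i\mid\beta_U]=1$ for $i\notin U$.

\smallskip
\noindent(N3) Increasing the pinnings adds independent nonnegative random variables to the $\beta_i$. This is read off the Laplace transform of \eqref{density}, in which $\eta_i$ enters only through a factor $\exp(-\eta_i(\sqrt{1+\lambda_i}-1))$.

\smallskip
\noindent(N4) Let $k\in\R_+^V$ and let $F$ be convex. Then $\E F(\langle k,\psi\rangle)$ does not increase when a weight or a pinning is increased, or when a set of vertices is wired. In the latter case the vertices of the set all receive the value of the field at the new vertex.

\smallskip
Let $\xi_K$ be an inverse Gaussian variable, with density
\[
\sqrt{K/(2\pi x^3)}\;e^{-K(x-1)^2/(2x)},\qquad x>0.
\]
It has mean $1$ and variance $1/K$, and $\E\xi_K^q=\E\xi_K^{1-q}$ for all $q$. For $K\le1$ we have
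\begin{equation}\label{ig}
\E\xi_K^q\asymp K^{\min(q,1-q)}\quad(q\ne\tfrac12),\qquad \E\xi_K^{1/2}\asymp\sqrt K\log(e/K).
\end{equation}
Replacing $\eta$ by $\sqrt{1+t}\,\eta$ in \eqref{density} gives the Laplace transform of $\langle\eta,\psi\rangle$, and shows that in any network
\begin{equation}\label{total}
\langle\eta,\psi\rangle/\|\eta\|_1\ \text{ has the law of }\ \xi_{\|\eta\|_1}.
\end{equation}
For $o\in V$ we define the \emph{effective pinning}
\begin{equation}\label{K}
K_o=\eta_o+\sum_{i,j\in V\setminus\{o\}}W_{oi}\,G_{V\setminus\{o\}}(i,j)\,\eta_j.
\end{equation}
By (N2), given $K_o$, the variable $\psi_o$ has the law of $\xi_{K_o}$. Hence
\begin{equation}\label{onepoint}
\E\psi_o^s=\E\psi_o^{1-s}\asymp\E(K_o\wedge1)^s,\qquad 0<s<\tfrac12,
\end{equation}
with constants depending only on $s$.

The next lemma is a form of the coarse-graining identity of \cite{dmr1}.

\begin{lemma}\label{split}
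Let $U\subset V$, and let $p$ be a probability vector on $U$ such that $W_{ij}=p_iW(U,j)$ for all $i\in U$ and $j\in(V\setminus U)\cup\{\delta\}$. Then, whatever the weights inside $U$, the vector $(\langle p,\psi_U\rangle,\psi_{V\setminus U})$ has the law of the field of the network in which $U$ is wired.
\end{lemma}

\begin{proof}
By (N2), $\beta_{V\setminus U}$ has the same law in the two networks. Condition on it. The pinning on $U$ becomes $Kp$, where $K$ is the effective pinning of the wired vertex. By \eqref{total}, $\langle p,\psi_U\rangle$ has the law of $\xi_K$, as does the field at the wired vertex. Finally, the equation $H\psi=\eta$ on $V\setminus U$ determines $\psi_{V\setminus U}$ from $\beta_{V\setminus U}$ and $\langle p,\psi_U\rangle$, in the same way in both networks.
\end{proof}

We now pass to $\R^d$, where $|A|$ denotes the volume of $A$. Put
\[
J(x,y)=g\,|x-y|^{-2d}.
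\]
Let $\Om\subset\R^d$ be open and let $\eta:\Om\to(0,\infty)$ be continuous. A \emph{cell network} $\NN$ is a network whose vertices are disjoint bounded Borel subsets of $\Om$ of positive volume, called cells, and whose pinnings are positive. Its densities are
\[
j(x,y)=\frac{W_{AB}}{|A||B|},\qquad e(x)=\frac{\eta_A}{|A|},\qquad x\in A,\ y\in B,\ A\ne B.
\]
Its random measure is $M_\NN(dx)=\sum_A\psi_A\1_A(x)\,dx$. We call $\NN$ \emph{admissible} if $j\le J$ and $e\le\eta$ wherever $j$ and $e$ are defined.

A sequence of admissible networks is \emph{approximating} if the following holds for every compact $D\subset\Om$ and every $\e>0$.
\begin{itemize}
\item The cells cover $D$ for large $n$, and the largest diameter of a cell meeting $D$ tends to $0$.
\item $e_n\to\eta$ uniformly on $D$, and $j_n\to J$ uniformly on $\{(x,y)\in D^2:|x-y|\ge\e\}$.
\end{itemize}
We then write $M_n$ for the measure of the $n$-th network.

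\begin{lemma}\label{compare}
Consider an approximating sequence and an admissible network $\NN$. Let $k\ge0$ be constant on each cell of $\NN$ and zero elsewhere. For every convex Lipschitz function $F$,
\[
\limsup_{n\to\infty}\E F(M_n(k))\le\E F(M_\NN(k)).
\]
\end{lemma}

\begin{proof}
All our measures have mean at most the Lebesgue measure. Changing $k$ by a function of small $L^1$ norm therefore changes both sides by a small amount, uniformly in $n$. Moreover the law of the field depends continuously on the weights and the positive pinnings. So we may replace each cell of $\NN$ by a compact subset of almost full volume, and multiply the densities by $1-\e$. Thus we assume that the cells $A$ of $\NN$ are compact, and that $j\le(1-\e)J$ and $e\le(1-\e)\eta$.

These cells are at positive distance from one another. For large $n$ they are covered by the cells of the $n$-th network, each of which meets at most one of them. Also $j_n\ge j$ and $e_n\ge e$ wherever $j$ and $e$ are defined.

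Cut the cells of the $n$-th network along the sets $A$, and discard the pieces of volume zero. Keep the densities $j_n,e_n$, and put weight zero between pieces of the same cell. Let $\tilde M_n$ be the measure of the resulting network.

Now delete all its edges except the pinnings and the edges joining pieces of two different sets $A$, and lower the densities on the sets $A$ to $j$ and $e$. By (N4) this increases $\E F(\tilde M_n(k))$. By Lemma \ref{split}, the pieces of each $A$ may then be wired without changing the law of the integral of $k$. Hence
\[
\E F(\tilde M_n(k))\le\E F(M_\NN(k)).
\]
Let $k_n$ be the average of $k$ over the cells of the $n$-th network. By Lemma \ref{split} again, $M_n(k)=M_n(k_n)$ has the law of $\tilde M_n(k_n)$. Since $\E|\tilde M_n(k_n)-\tilde M_n(k)|\le\|k_n-k\|_1\to0$, the result follows.
\end{proof}

Recall that a M\"obius transformation $\varphi$ of $\R^d\cup\{\infty\}$ is a composition of reflections and inversions in spheres. Its dilation factor $|\varphi'|$ satisfies $|\varphi(x)-\varphi(y)|^2=|\varphi'(x)||\varphi'(y)||x-y|^2$, so that
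\begin{equation}\label{mobius}
J(\varphi(x),\varphi(y))\,|\varphi'(x)|^d\,|\varphi'(y)|^d=J(x,y).
\end{equation}

\begin{theorem}\label{continuum}
There is a random Radon measure $M=M_{\Om,\eta}$ on $\Om$, whose mean is the Lebesgue measure, with the following properties. Here $k$ is any bounded Borel function with compact support in $\Om$.

\noindent i) For every approximating sequence, $M_n$ converges in law to $M$ in the vague topology, and $M_n(k)$ converges to $M(k)$ in law and with all moments of positive integer order.

\noindent ii) If $\NN$ and $k\not\equiv0$ are as in Lemma \ref{compare}, then $\E M(k)^q\le\E M_\NN(k)^q$ for $q\notin[0,1]$. The reverse inequality holds for $q\in[0,1]$.

\noindent iii) Let $\varphi$ be a M\"obius transformation without a pole in $\Om$, and define $\eta'$ on $\varphi(\Om)$ by $\eta'(\varphi(x))|\varphi'(x)|^d=\eta(x)$. Then the image of $|\varphi'|^dM_{\Om,\eta}$ under $\varphi$ has the law of $M_{\varphi(\Om),\eta'}$.
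\end{theorem}

\begin{proof}
We first construct an approximating sequence, in a form suited to iii). Let $D_n$ be compact sets whose interiors increase to $\Om$. Cover $D_n$ by disjoint cubes of a common side at most $1/n$, with closures in $\Om$. Take the side so small that $|\varphi'|^d$ varies by a factor at most $1+1/n$ on each cube. Set
\begin{equation}\label{example}
W_{AB}=\frac{|A||B|}{(1+1/n)^2}\inf_{A\times B}J,\qquad \eta_A=\frac{|A|}{1+1/n}\inf_A\eta.
\end{equation}
This sequence is approximating.

i) Let $(M_n)$ and $(M'_m)$ come from two approximating sequences. Let $k\ge0$, and let $k_m$ be its average over the cells of the $m$-th network of the second sequence. Lemma \ref{compare} gives, for large $m$,
\[
\limsup_n\E e^{-M_n(k)}\le\E e^{-M_m'(k)}+\|k-k_m\|_1.
\]
Hence $\limsup_n\E e^{-M_n(k)}\le\liminf_m\E e^{-M'_m(k)}$. The two sequences are arbitrary, so the Laplace functionals converge to a limit which does not depend on the sequence. The bound on the means gives tightness, and convergence in law follows.

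Let $D\subset\Om$ be a compact set of positive volume, and let $D'_n$ be the union of the cells that meet it. For large $n$ we have $e_n\ge c>0$ on $D'_n$. Delete all the edges other than the pinnings, and lower $e_n$ to $c$ on $D'_n$. By (N4) and \eqref{total}, the $q$-th moment of $M_n(D_n')/|D_n'|$ is at most that of $\xi_{c|D'_n|}$, for every $q\ge1$. So all these moments are bounded in $n$, and the mean of $M$ is the Lebesgue measure. The convergence of $M_n(k)$ extends from continuous to Borel $k$ by approximation in $L^1$, and the moments converge by uniform integrability.

ii) Apply Lemma \ref{compare} and i), and approximate $x^q$ from below by convex or concave Lipschitz functions.

iii) Keep the weights and pinnings \eqref{example}, but replace each cell $A$ by $\varphi(A)$. For $x\in A$, the ratio $|\varphi(A)|/(|A||\varphi'(x)|^d)$ lies between $(1+1/n)^{-1}$ and $1+1/n$. By \eqref{mobius}, the new sequence is admissible and approximating for $(\varphi(\Om),\eta')$. The field is unchanged, and
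\[
\sum_A\psi_A\int_{\varphi(A)}k=\sum_A\psi_A\int_A(k\circ\varphi)\,|\varphi'|^d.
\]
We conclude by applying i) to both sides.
\end{proof}

\section{The scaling limit of the mixing field}

Let $\Om\subset\R^d$ be a bounded nonempty open set whose boundary has volume zero. We put
\[
\eta_\Om(x)=\int_{\R^d\setminus\Om}J(x,y)\,dy,\qquad M_\Om=M_{\Om,\eta_\Om}.
\]
For $a>0$ and $x\in\Z^d$, let $C_x=a(x+[0,1)^d)$, and let $V_a$ be the set of sites $x$ such that $C_x$ meets $\Om$. Let $\psi$ be the field of the network on $V_a$ with weights $W(x-y)$, in which $\Z^d\setminus V_a$ is wired to the root. Define
\[
M^{(a)}(du)=\sum_{x\in V_a}\psi_x\1_{C_x}(u)\,du.
\]

\begin{theorem}\label{lattice}
Let $d\ge1$ and $g>0$, and assume \eqref{weights}.

\noindent i) As $a\to0$, the restriction of $M^{(a)}$ to $\Om$ converges in law to $M_\Om$ in the vague topology. For $k\in C_c(\Om)$, all moments of $M^{(a)}(k)$ of positive integer order converge.

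\noindent ii) Let $\varphi$ be a M\"obius transformation without a pole in $\overline\Om$. Then the image of $|\varphi'|^dM_\Om$ under $\varphi$ has the law of $M_{\varphi(\Om)}$.
\end{theorem}

\noindent N.B.: 1) The limit depends on the weights only through $g$. By Theorem \ref{continuum}, it is also the limit along irregular meshes.

\noindent 2) For $d\ge3$, every conformal map between connected open sets is a M\"obius transformation, by Liouville's theorem.

\smallskip
The nature of the limit is governed by the following estimate. It concerns the weights $g|x-y|^{-2d}$, and by (N4) it extends to all smaller weights. Let $\La_r=[-r,r]^d\cap\Z^d$. For integers $1\le r\le R$, consider the network on $\La_R$ in which $\La_r$ is wired to a vertex $o$ and $\Z^d\setminus\La_R$ is wired to the root. Set
\[
f_s(r,R)=\E\psi_o^s.
\]

\begin{proposition}\label{decay}
\noindent i) There is $g_0=g_0(d)>0$ with the following property. If $d=1$ or $g\le g_0$, then there are $C,\theta>0$ such that $f_{1/4}(r,R)\le C(r/R)^\theta$ for all $r\le R$.

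\noindent ii) Let $0<s<1/2$ and $0<\theta<ds$. If $g$ is small enough, depending on $d,s,\theta$, then there is $C$ such that $f_s(r,R)\le C(r/R)^\theta$ for all $r\le R$.
\end{proposition}

Fix a point of $\Om$, and let $Q_r$ be the cube of side $r$ centred at it. For $q\in\R$ define
\[
m_q(r)=\E\Big(\frac{M_\Om(Q_r)}{|Q_r|}\Big)^q.
\]
The lower and upper multifractal exponents are
\[
\underline\Delta_q=\liminf_{r\to0}\frac{\log m_q(r)}{\log r},\qquad
\overline\Delta_q=\limsup_{r\to0}\frac{\log m_q(r)}{\log r}.
\]

\begin{theorem}\label{multifractal}
\noindent i) For every $g>0$ there is $\gamma>0$ such that $\E M_{\Om,\eta}(Q)^2\le C|Q|^{1+\gamma}$ for all cubes $Q$ contained in a given compact subset of $\Om$. Almost surely, $M_{\Om,\eta}$ has full support and no atoms. This holds for every pair $(\Om,\eta)$ of Section 2.

\noindent ii) If $d=1$ or $g\le g_0$, then $\underline\Delta_{1/4}>0$, and $M_\Om$ is almost surely singular with respect to the Lebesgue measure.

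\noindent iii) For every $q\in\R$,
\[
\lim_{g\to0}\underline\Delta_q=\lim_{g\to0}\overline\Delta_q=d\min(q,1-q).
\]
\end{theorem}

\begin{remark}
The limit in iii) is the strong multifractality spectrum of the physics literature \cite{em}. A parabola $\Delta_q=cq(1-q)$ satisfies $\Delta_2=-8\Delta_{1/2}$, whereas for small $g$ the two exponents are close to $-d$ and $d/2$. So M\"obius covariance alone does not force a parabolic spectrum, in any dimension. We make no claim about the further assumptions of \cite{pg}.
\end{remark}

\begin{remark}
When $d\ge3$, some restriction on $g$ is needed in ii). For large nearest-neighbour weights, the fields in finite domains with wired exterior are conditional expectations of a stationary ergodic field in $L^2$; see \cite{sz}, which relies on \cite{dsz}. By the ergodic theorem and (N4), $\Var M^{(a)}(k)\to0$ for $W(z)=g(|z|+\sqrt d)^{-2d}$ with $g$ large. In that case $M_\Om$ is the Lebesgue measure.
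\end{remark}

\section{Proof of Theorem \ref{lattice}, Proposition \ref{decay} and Theorem \ref{multifractal}}

\subsection{Proof of Theorem \ref{lattice}}

Let $u\in C_x$ and $v\in C_y$, with $x\ne y$. Then $|u-v|\le a(|x-y|+\sqrt d)$, so \eqref{weights} gives
\begin{equation}\label{below}
a^{-2d}\,W(x-y)\le J(u,v).
\end{equation}
The ratio of the two sides tends to $1$ as $a\to0$, uniformly on $\{|u-v|\ge\e\}$. It only remains to deal with the cubes $C_x$ that meet both $\Om$ and its complement. We do this in two ways.

First, keep only the cubes contained in $\Om$, with their pinnings, and delete their edges to the other cubes of $V_a$.

Second, use Lemma \ref{split} to cut each boundary cube into $C_x\cap\Om$ and $C_x\setminus\Om$, with weight zero between the two pieces. Then wire the pieces outside $\Om$ to the root.

By \eqref{below}, both constructions give admissible networks for $(\Om,\eta_\Om)$. Since $|\partial\Om|=0$, both are approximating along any sequence $a\to0$. Let $k\in C_c(\Om)$ be nonnegative, and let $a$ be small. By (N4), for every convex $F$, the value of $\E F(M^{(a)}(k))$ lies between the corresponding values for these two networks. So i) follows from Theorem \ref{continuum} i).

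By \eqref{mobius} we have $\eta_{\varphi(\Om)}(\varphi(x))|\varphi'(x)|^d=\eta_\Om(x)$. So ii) follows from Theorem \ref{continuum} iii). \qed

\subsection{Four operations on networks}

Fix $s\in(0,1/2)$. For a network $\NN$ with a marked vertex $o$, write $f(\NN)=\E\psi_o^s$. By (N4), $f$ increases when we raise weights or wire vertices.

\begin{lemma}\label{operations}
The following hold, with constants $C$ depending only on $s$.

\noindent i) Let $U\ni o$ be a set of vertices with no pinning, whose edges to the rest of the network all end at one vertex $\sigma$. Then $f(\NN)=f(\NN')f(\NN'')$. Here $\NN'$ is the network on $U$ with root $\sigma$, and $\NN''$ is the network on $V\setminus U$ with marked vertex $\sigma$.

\noindent ii) If $\NN'$ is obtained by multiplying the weights at $o$, including $\eta_o$, by factors at most $b\ge1$, then $f(\NN')\le Cb^sf(\NN)$.

\noindent iii) If $\NN'$ is obtained by adding a pinning $\eta'$, then $f(\NN')\le C(f(\NN)+\|\eta'\|_1^s)$.

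\noindent iv) Let $v$ be a nonzero nonnegative vector on $V\cup\{\delta\}$. Suppose that the weights of $\NN$ and of another network $\NN^0$ on $V$ satisfy
\[
W_{ij}\le W^0_{ij}+\frac{v_iv_j}{2(1+\|v\|_1)},\qquad i,j\in V\cup\{\delta\},\ i\neq j.
\]
Let $\NN'$ be $\NN^0$ with one more vertex $z$, joined to each $i$ by an edge of weight $v_i$. Then $f(\NN)\le2f(\NN')$.
\end{lemma}

\begin{proof}
i) Given $\beta_U$, the network on $V\setminus U$ described in (N2) is $\NN''$, whatever the value of $\beta_U$. Moreover $\psi_U=\psi_\sigma\,G_UW_{\cdot\sigma}$, and $G_UW_{\cdot\sigma}$ is the field of $\NN'$.

ii) We may assume that all the factors equal $b$. The law of $\beta_{V\setminus\{o\}}$ is then changed by an increase of the pinnings. By (N3) and \eqref{K}, there is a coupling in which $K'_o\le bK_o$. Now use \eqref{onepoint}.

iii) Write \eqref{K} for $\NN'$, and separate the terms containing $\eta$ from those containing $\eta'$. By (N3), the sum of the former is stochastically at most $K_o$. The vector $G_{V\setminus\{o\}}W_{\cdot o}$ is bounded by the field of the network in which $o$ is wired to the root, and this field has mean $1$. So the sum of the latter terms has mean at most $\|\eta'\|_1$. Use \eqref{onepoint} and Jensen's inequality.

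iv) Put $T=\|v\|_1$. By (N2), $\beta_z$ has the law of $T/\xi_T$, whose mean is $1+T$. Thus $\beta_z\le2(1+T)$ with probability at least $1/2$. Given $\beta_z$, the field on $V$ is that of the network with weights $W^0_{ij}+v_iv_j/\beta_z$. On the event above these weights dominate those of $\NN$, and we conclude by (N4).
\end{proof}

\subsection{Proof of Proposition \ref{decay}}

In this subsection $W_{xy}=g|x-y|^{-2d}$. We first show that a weak coupling stays weak at all scales. The argument is in the spirit of the finite-volume criteria of \cite{asfh}.

\begin{lemma}\label{weak}
If $g$ is small enough, then $\sup_{L\ge1}f_{1/4}(L,3L)\le Cg^{1/8}$, where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
Take $s=1/4$ and write $\phi(L)=f_{1/4}(L,3L)$. All constants depend only on $d$. If $L<10$, wiring everything outside $\La_L$ to the root gives $\phi(L)\le Cg^{1/4}$.

Let now $L\ge10$ and $\ell=\lfloor L/10\rfloor$. Call an edge $\{x,y\}$ of $\Z^d$ \emph{short} if $\|x-y\|_\infty\le\ell$, and \emph{long} otherwise. Let $\tilde f$ be defined like $f_{1/4}$, but with the short edges only.

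\smallskip
\emph{Removing the long edges.} Let $p$ be the uniform probability on $\La_{3L}$. A long edge inside $\La_{3L}$ has weight at most $C_1g\,p_xp_y$. The long edges from $x$ to the exterior have total weight at most $C_1g\,p_x$. Put $\lambda=2\sqrt{C_1g}$, and assume $\lambda\le1$.

Apply Lemma \ref{operations} iv) with $v=\lambda p$, where the values of $v$ on $\La_L$ are added up at $o$. For $\NN^0$ take the network with the long edges inside $\La_{3L}$ deleted. Then wire the new vertex to the root. The result is the network of short edges, with an extra pinning of total mass at most $C_1g+\lambda$. By Lemma \ref{operations} iii),
\begin{equation}\label{step1}
\phi(L)\le C\big(\tilde f(L,3L)+g^{1/8}\big).
\end{equation}

\smallskip
\emph{Cutting the annulus in two.} No short edge jumps over the shell $\La_{2L+\ell}\setminus\La_{2L}$. Wiring this shell and using Lemma \ref{operations} i), we get
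\begin{equation}\label{step2}
\tilde f(L,3L)\le\tilde f(L,2L)\,\tilde f(2L+\ell,3L).
\end{equation}

\smallskip
\emph{Covering by small cubes.} We claim that both factors in \eqref{step2} are at most $C\phi(\ell)$. Let $(A,B)$ be $(\La_L,\La_{2L})$ or $(\La_{2L+\ell},\La_{3L})$. We use the short edges only, and realize all variables with the vector $\beta$ of the network on $B$ with wired exterior.

For $A'\subset B'\subset B$, consider the paths from $A'$ to $\Z^d\setminus B'$ whose intermediate vertices lie in $B'\setminus A'$. Give each path the product of its edge weights, divided by the product of the $\beta$'s at its intermediate vertices. Let $K(A',B')$ be the sum of these weights. By (N1) and (N2), it is distributed as the effective pinning of the wired set $A'$ in the network on $B'$.

Write $A$ as a union of a bounded number of translates $A_i$ of $\La_\ell$. The concentric translates $B_i$ of $\La_{3\ell}$ lie in $B$. We have $K(A,B)\le\sum_iK_i$, where $K_i$ collects the paths which start in $A_i$. Cut such a path at its first vertex $y$ outside $B_i$. This gives
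\[
K_i=\sum_{y\notin B_i\cup A}\kappa_i(y)\chi(y).
\]
Here $\kappa_i$ is a function of $\beta_{B_i\setminus A}$, and $\sum_y\kappa_i(y)\le K(A_i,B_i)$. The factor $\chi(y)$ equals $1$ outside $B$, and equals $(G_{B\setminus A}W(\cdot,\Z^d\setminus B))(y)$ on $B\setminus A$.

The function $\chi$ is bounded by the field of the network on $B\setminus A$ with wired exterior. So (N2) gives $\E[\chi(y)\mid\beta_{B_i\setminus A}]\le1$ for $y\notin B_i\cup A$. The function $x\mapsto(x\wedge1)^{1/4}$ is increasing, concave and subadditive, hence
\[
\E(K(A,B)\wedge1)^{1/4}\le\sum_i\E(K(A_i,B_i)\wedge1)^{1/4}\le C\tilde f(\ell,3\ell)\le C\phi(\ell).
\]
By \eqref{onepoint}, this proves the claim.

\smallskip
Together with \eqref{step1} and \eqref{step2}, the claim gives
\[
\phi(L)\le C_2\big(\phi(\ell)^2+g^{1/8}\big).
\]
We may take $C_2$ so large that $\phi(L)\le C_2g^{1/8}$ for $L<10$. If $4C_2^2g^{1/8}\le1$, induction on $L$ yields $\phi(L)\le2C_2g^{1/8}$ for all $L$.
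\end{proof}

The next lemma glues two ranges of scales.

\begin{lemma}\label{glue}
Let $0<s<1/2$. For integers $1\le r\le r'\le\rho$ and $R\ge2\rho$,
\[
f_s(r,R)\le C\big(f_s(r,r')+(r'/\rho)^{ds}\big)\,f_s(2\rho,R),
\]
where $C$ depends only on $d$, $s$ and $\max(g,1)$.
\end{lemma}

\begin{proof}
Let $U=\La_\rho$ and $S=\La_{2\rho}\setminus U$, and let $p$ be the uniform probability on $U$. For $y\notin\La_{2\rho}$ set $u_y=\#U\max_{x\in U}W_{xy}$. Then
\[
W_{xy}\le p_xu_y\quad(x\in U),\qquad u_y\le C_3W(U,y),\qquad\|u\|_1\le C_3g,
\]
with $C_3$ depending only on $d$.

Put $b=4(1+C_3g)$ and $v=b(p+u)$, where the values of $v$ are added up on the wired sets. We have $2(1+\|v\|_1)\le b^2$. So Lemma \ref{operations} iv) allows us to delete all edges from $U$ to $\Z^d\setminus\La_{2\rho}$ and to add a vertex $z$ with weights $v$, at the cost of a factor $2$.

Wire $S\cup\{z\}$ to a single vertex $\sigma$. The set $U$ is now attached to the rest only through $\sigma$, so Lemma \ref{operations} i) applies. It remains to bound the two factors.

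In the outer network, the weight between $\sigma$ and $y$ is
\[
W(S,y)+bu_y\le(1+C_3b)\,W(\La_{2\rho},y).
\]
By Lemma \ref{operations} ii), the outer factor is at most $Cf_s(2\rho,R)$.

In the inner network, wire $U\setminus\La_{r'}$ to the root. The pinning of $x\in\La_{r'}$ is then at most $W(x,\Z^d\setminus\La_{r'})+bp_x$. The second term has total mass at most $Cb(r'/\rho)^d$. By Lemma \ref{operations} iii), the inner factor is at most $C(f_s(r,r')+(r'/\rho)^{ds})$.
\end{proof}

We can now prove part ii) of the proposition. Let $g\le1$, and apply Lemma \ref{glue} with $r'=3r$ and $\rho=Nr$, where $N\ge3$ is an integer. For $R\ge2Nr$ we obtain
\[
f_s(r,R)\le C\big(f_s(r,3r)+N^{-ds}\big)f_s(2Nr,R),
\]
where $C$ depends only on $d$ and $s$. Choose $N$ so that $2CN^{-ds}\le(2N)^{-\theta}$. By Lemma \ref{weak} and \eqref{onepoint}, $\sup_rf_s(r,3r)\to0$ as $g\to0$. So for small $g$,
\[
f_s(r,R)\le(2N)^{-\theta}f_s(2Nr,R).
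\]
Iterating and using $f_s\le1$ gives ii). Taking $s=1/4$ gives i) for small $g$.

It remains to treat $d=1$ with $g$ arbitrary. We use the fact, due to Poudevigne \cite{poudevigne}, that $\E K_o$ is at most the classical effective conductance between $o$ and $\delta$. We recall the reason. When one vertex $x$ is eliminated by (N2), the new weights have as their mean the star-mesh transform of the old ones, because $\E\beta_x^{-1}=1/\sum_jW_{xj}$. The classical conductance is concave in the weights and invariant under this transform, so its mean does not increase. When only $o$ is left, it equals $K_o$.

Let $R=Nr$ with $N\ge3$. In the Dirichlet principle, use the function of $|x|$ that equals $0$ on $\La_r$, equals $\log(|x|/r)/\log N$ for $r\le|x|\le R$, and equals $1$ beyond. We have the elementary bounds
\[
\sum_{0\le m<n}\frac{\log^2(n/(m\vee1))}{(n-m)^2}\le\frac Cn,\qquad
\sum_{0\le m<R<n}\frac{\log^2(R/(m\vee1))}{(n-m)^2}\le C.
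\]
Summing the first over $r<n\le R$ and adding the second, we find that the energy is at most $Cg/\log N$. By \eqref{onepoint}, $\sup_rf_{1/4}(r,Nr)\to0$ as $N\to\infty$.

Lemma \ref{glue} with $r'=Nr$ and $\rho=N^2r$ now gives $f_{1/4}(r,R)\le\frac12f_{1/4}(2N^2r,R)$ for some fixed $N$ and all $R\ge2N^2r$. Iterating completes the proof of i). \qed

\subsection{Proof of Theorem \ref{multifractal} i)}

Fix a cube $Q_0$ with closure in $\Om$, and let $\eta_0=\inf_{Q_0}\eta$. Let $\NN_n$ be the network whose cells are the dyadic subcubes of $Q_0$ of generation $n$, with densities
\[
e=\eta_0,\qquad j(x,y)=g\,(\sqrt d\,\sigma(x,y))^{-2d}.
\]
Here $\sigma(x,y)$ is the side of the smallest dyadic subcube containing $x$ and $y$. This network is admissible. Two cells with the same parent are joined by the weight $w=g(2\sqrt d)^{-2d}$, whatever $n$ is. Let $v_n$ be the variance of the field at a cell of $\NN_n$. By symmetry it does not depend on the cell.

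Let $P$ be a cube of generation $n-1$, and condition on $\beta$ outside $P$. By (N2), the $2^d$ children of $P$ form a network with a common pinning $h$ and weights at least $w$. By \eqref{total} and Lemma \ref{split}, we have $v_{n-1}=\E[1/(2^dh)]$.

To bound the conditional variance at one child, use (N4) to keep only one of its edges, with weight $w$. Its effective pinning then has the law of $h(1+w\xi_{w+h}/(w+h))$. So the conditional variance is at most
\[
\frac1h\,\E\Big[\Big(1+\frac{w\,\xi_{w+h}}{w+h}\Big)^{-1}\Big],
\]
where the expectation is taken with $h$ fixed. By continuity, this expectation is at most $1-c$ for all $h\in[0,1]$, for some $c=c(w)\in(0,1/4]$. For $h>1$ the displayed bound is at most $1$. Therefore
\[
v_n\le(1-c)2^dv_{n-1}+1,\qquad\text{and hence}\qquad v_n\le C\big((1-c)2^d\big)^n.
\]

Define $\gamma$ by $2^{-d\gamma}=1-c$. By Theorem \ref{continuum} ii), every cell $Q$ of $\NN_n$ satisfies
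\[
\E M(Q)^2\le|Q|^2(1+v_n)\le C|Q|^{1+\gamma}.
\]
The bound for general cubes follows by covering. Summing over the cells of $\NN_n$ and letting $n\to\infty$ shows that $M$ has no atoms in $Q_0$.

Finally, apply Theorem \ref{continuum} ii) to the network with a single cell $Q$. It gives $\E M(Q)^{-1}<\infty$, so $M$ has full support. \qed

\subsection{Proof of Theorem \ref{multifractal} ii) and iii)}

We compare $m_q$ with two other quantities. First apply Theorem \ref{continuum} ii) to the network with the single cell $Q_r$, whose pinning $|Q_r|\inf_{Q_r}\eta_\Om$ is of order $r^d$. By \eqref{ig}, for small $r$,
\begin{equation}\label{single}
\begin{aligned}
m_q(r)&\ge c\,r^{d\min(q,1-q)}&&\text{if }0<q<1,\\
m_q(r)&\le C\,r^{d\min(q,1-q)}&&\text{if }q\notin[0,1].
\end{aligned}
\end{equation}

Next take lattice weights satisfying \eqref{weights}, and fix a cube $Q_{r_0}$ with closure in $\Om$. Centre the lattice boxes at the site whose cell contains the centre of $Q_r$. Wire a box of radius of order $r/a$ whose cells cover $Q_r$. Wire to the root the complement of a box of radius of order $r_0/a$ whose cells lie in $Q_{r_0}$. Finally raise the weights to $g|x-y|^{-2d}$. By (N4), Theorem \ref{lattice} and Fatou's lemma, for $0<q<1$ and small $r$,
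\[
m_q(r)\le\limsup_{a\to0}f_q\big(\lceil r/a\rceil+1,\lfloor r_0/(4a)\rfloor\big).
\]
We have $f_{1-s}=f_s$ by \eqref{onepoint}, and $f_{1/2}\le Cf_s$ for $s<1/2$ by \eqref{ig}. So whenever Proposition \ref{decay} holds with exponents $s$ and $\theta$,
\begin{equation}\label{wired}
m_s(r)+m_{1-s}(r)+m_{1/2}(r)\le Cr^\theta.
\end{equation}

If $d=1$ or $g\le g_0$, this gives $\underline\Delta_{1/4}>0$ at every point of $\Om$. The density of the absolutely continuous part of $M_\Om$ is the almost everywhere limit of $M_\Om(Q_r)/|Q_r|$. By Fatou's lemma and Fubini's theorem it vanishes almost surely. This proves ii).

We turn to iii), where the cases $q=0,1$ are trivial. For $0<q<1$, combine \eqref{single} with \eqref{wired} and Proposition \ref{decay} ii). Take $s=\min(q,1-q)$, or $s$ close to $1/2$ if $q=1/2$, and take $\theta$ close to $ds$.

For the other values of $q$, fix $s=1/4$. Jensen's inequality, and H\"older's inequality together with $m_1=1$, give
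\[
m_q\ge m_s^{\,q/s}\quad(q<0),\qquad m_q\ge m_{1-s}^{\,-(q-1)/s}\quad(q>1).
\]
By \eqref{wired}, $\overline\Delta_q\le(\theta/s)\min(q,1-q)$. By \eqref{single}, $\underline\Delta_q\ge d\min(q,1-q)$. Since $\theta/s$ can be taken arbitrarily close to $d$ as $g\to0$, the proof is complete. \qed

\section{Back to the Vertex-Reinforced Jump Process}

The two-point function $\langle y_xy_{x'}\rangle$ of the $\mathbb H^{2|2}$ spins equals $\E G(x,x')=\Cov(\psi_x,\psi_{x'})$. So Theorem \ref{lattice} shows that it has a M\"obius covariant limit in the sense of measures. The same function describes the displacement of the VRJP. Consider a finite graph with constant pinning $h$. Let $Y$ be the VRJP on this graph, without the root, and let $\tau_h$ be an independent exponential time of rate $h$. The isomorphism theorem of Bauerschmidt, Helmuth and Swan \cite{bhs} gives
\begin{equation}\label{bhs}
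\Pb_x(Y_{\tau_h}=x')=h\,\E G(x,x').
\end{equation}

On $\Z^d$, with weights \eqref{weights}, the total jump rate of the VRJP at time $t$ is at most $(1+t)\sum_zW(z)$. The process is therefore well defined. It can be coupled with the VRJP on $\La_N$ so that the two agree until it first leaves $\La_N$.

\begin{theorem}\label{walk}
Assume \eqref{weights}, and suppose that $d=1$ or $g\le g_0$. Let $Y$ be the VRJP on $\Z^d$ started at $0$. As $h\to0$, the law of $h^{1/d}Y_{\tau_h}$ converges to a probability measure $\varrho$ on $\R^d$. This measure depends only on $d$ and $g$, is invariant under orthogonal transformations, and has no atoms. With $M=M_{\R^d,1}$, it is characterized by
\begin{equation}\label{cov}
\Cov(M(k),M(k'))=\iint k(x)k'(x+z)\,dx\,\varrho(dz),\qquad k,k'\in C_c(\R^d).
\end{equation}
\end{theorem}

For $d\ge3$, the walk without reinforcement is diffusive and transient, whereas the VRJP moves on the smaller scale $t^{1/d}$.

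\begin{proof}
Put $a=h^{1/d}$, and let $\varrho_a$ be the law of $aY_{\tau_h}$. We use the network on $\La_N$ with weights $W(x-y)$, with no edges to the exterior, and with constant pinning $h$.

\smallskip
\emph{Tightness.} Let $a\le1$, $r=\lceil1/a\rceil$ and $r<R<N$. Put $A=\La_r$, $T=\La_R\setminus A$ and $B=\La_N\setminus\La_R$. By \eqref{bhs}, the variable $X=h^2\langle\1_A,G\1_B\rangle$ satisfies
\[
\E X=h\sum_{x\in A}\Pb_x(Y_{\tau_h}\notin\La_R),
\]
where $Y$ is the VRJP on $\La_N$.

Condition on $\beta_T$. Let $W'$ be the weights given by (N2), let $G'_A$ be the corresponding Green matrix of $A$, and set $K'=W'(A,B)$. Cutting each path at its first step from $A$ to $B$ gives
\[
X=\sum_{x\in A,\,y\in B}(G'_A\,h\1_A)(x)\,W'_{xy}\,(G\,h\1_B)(y).
\]
The last factor is at most $\psi_y$, whose mean given $\beta_{T\cup A}$ is $1$. The first factor is at most the field of the conditioned network with $B$ wired to the root, whose mean given $\beta_T$ is $1$. Hence $\E[X\mid\beta_T]\le K'$. Also $X\le h\sum_{x\in A}\psi_x$, so that $\E[X\mid\beta_T]\le h\,\#A\le C$. Therefore $\E X\le C\,\E(K'\wedge1)$.

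Take $N$ so large that $W(x,\Z^d\setminus\La_N)\le h$ for all $x\in\La_R$. By (N3), $K'$ is stochastically at most the effective pinning of the wired set $\La_r$, in the network on $\La_R$ with wired exterior and no additional pinning. By \eqref{onepoint}, (N4) and Proposition \ref{decay} i), we get $\E X\le C(r/R)^\theta$.

Let $N\to\infty$, and use $h\,\#A\ge1$ and translation invariance. For the VRJP on $\Z^d$ we obtain
\[
\Pb_0\big(\|Y_{\tau_h}\|_\infty>R+r\big)\le C(r/R)^\theta.
\]
Thus the family $(\varrho_a)$ is tight.

\smallskip
\emph{Identification of the limit.} Identify each $x\in\La_N$ with the cell $C_x$. The pinning density is $h/a^d=1$. By \eqref{below}, these networks are approximating for $(\R^d,1)$ whenever $a\to0$ and $aN\to\infty$.

Let $k,k'\in C_c(\R^d)$, and let $k_a,k'_a$ be their averages over the cells. By (N1) and \eqref{bhs}, when $N\to\infty$ with $a$ fixed, the covariance of the integrals of $k$ and $k'$ against the measure of the network tends to
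\[
\iint k_a(x)k'_a(x+z)\,dx\,\varrho_a(dz).
\]
Choose $N=N(a)$ so large that $aN\to\infty$ and that the error in this approximation tends to $0$ with $a$. By Theorem \ref{continuum} i), every limit point $\varrho$ of $(\varrho_a)$ satisfies \eqref{cov}. This identity determines $\varrho$, so $\varrho_a$ converges.

By Theorem \ref{continuum} iii), the law of $M$ is invariant under isometries. Hence $\varrho$ is invariant under orthogonal transformations. Finally, \eqref{cov} extends to indicators of cubes. For every $z\in\R^d$ and every small cube $Q$, Theorem \ref{multifractal} i) then gives
\[
|Q|\,\varrho(\{z\})\le\Cov(M(Q),M(Q+z))\le\Var M(Q)\le C|Q|^{1+\gamma}.
\]
Letting $|Q|\to0$ shows that $\varrho$ has no atoms.
\end{proof}

\footnotesize
\begin{thebibliography}{99}

\bibitem{asfh} M. Aizenman, J. Schenker, R. Friedrich and D. Hundertmark. Finite-volume fractional-moment criteria for Anderson localization. \emph{Comm. Math. Phys.} 224, 2001.

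\bibitem{anderson} P. W. Anderson. Absence of diffusion in certain random lattices. \emph{Phys. Rev.} 109, 1958.

\bibitem{bhs} R. Bauerschmidt, T. Helmuth and A. Swan. Dynkin isomorphism and Mermin--Wagner theorems for hyperbolic sigma models and recurrence of the two-dimensional vertex-reinforced jump process. \emph{Ann. Probab.} 47, 2019.

\bibitem{baumler} J. B\"aumler. Distances in $1/\|x-y\|^{2d}$ percolation models for all dimensions. \emph{Comm. Math. Phys.} 404, 2023.

\bibitem{dfh} J. Ding, Z. Fan and L.-J. Huang. Uniqueness of the critical long-range percolation metrics. Preprint, 2023.

\bibitem{dmr1} M. Disertori, F. Merkl and S. Rolles. The non-linear supersymmetric hyperbolic sigma model on a complete graph with hierarchical interactions. \emph{ALEA} 19, 2022.

\bibitem{dmr2} M. Disertori, F. Merkl and S. Rolles. Transience of vertex-reinforced jump processes with long-range jumps. Preprint, 2023.

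\bibitem{ds} M. Disertori and T. Spencer. Anderson localization for a supersymmetric sigma model. \emph{Comm. Math. Phys.} 300, 2010.

\bibitem{dsz} M. Disertori, T. Spencer and M. R. Zirnbauer. Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model. \emph{Comm. Math. Phys.} 300, 2010.

\bibitem{em} F. Evers and A. D. Mirlin. Anderson transitions. \emph{Rev. Mod. Phys.} 80, 2008.

\bibitem{hwz} Y. Huang, J. Wang and X. Zeng. Fine-graining and continuous space scaling limit of the $H^{2|2}$ model on the hierarchical lattice. Preprint, 2025.

\bibitem{levitov} L. S. Levitov. Delocalization of vibrational modes caused by electric dipole interaction. \emph{Phys. Rev. Lett.} 64, 1990.

\bibitem{lst} T. Lupu, C. Sabot and P. Tarr\`es. Fine mesh limit of the VRJP in dimension one and Bass--Burdzy flow. \emph{Probab. Theory Related Fields} 177, 2020.

\bibitem{mfdqs} A. D. Mirlin, Y. V. Fyodorov, F.-M. Dittes, J. Quezada and T. H. Seligman. Transition from localized to extended eigenstates in the ensemble of power-law random banded matrices. \emph{Phys. Rev. E} 54, 1996.

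\bibitem{pg} J. Padayasi and I. A. Gruzberg. Conformal invariance and multifractality at Anderson transitions in arbitrary dimensions. \emph{Phys. Rev. Lett.} 131, 2023.

\bibitem{poudevigne} R. Poudevigne-Auboiron. Monotonicity and phase transition for the VRJP and the ERRW. \emph{J. Eur. Math. Soc.} 26, 2024.

\bibitem{st} C. Sabot and P. Tarr\`es. Edge-reinforced random walk, vertex-reinforced jump process and the supersymmetric hyperbolic sigma model. \emph{J. Eur. Math. Soc.} 17, 2015.

\bibitem{stz} C. Sabot, P. Tarr\`es and X. Zeng. The vertex reinforced jump process and a random Schr\"odinger operator on finite graphs. \emph{Ann. Probab.} 45, 2017.

\bibitem{sz} C. Sabot and X. Zeng. A random Schr\"odinger operator associated with the vertex reinforced jump process on infinite graphs. \emph{J. Amer. Math. Soc.} 32, 2019.

\bibitem{wz} J. Wang and X. Zeng. VRJP recurrence and fractional-moment decay for the $H^{2|2}$ model's effective field on the hierarchical lattice. arXiv:2505.01337.

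\bibitem{zirnbauer} M. R. Zirnbauer. Fourier analysis on a hyperbolic supermanifold with constant curvature. \emph{Comm. Math. Phys.} 141, 1991.

\end{thebibliography}

\end{document}
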